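\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\AAA}{\mathscr A}
\newcommand{\BB}{\mathscr B}
\newcommand{\DD}{\mathscr D}
\newcommand{\PP}{\mathscr P}
\newcommand{\RRR}{\mathscr R}
\newcommand{\TT}{\mathscr T}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}

\title{Spacings between periodic points of Gauss shifts}
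\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the periodic points of the regular, even and backward continued fraction shifts at the scale of their mean spacing. For almost all fundamental discriminants, we prove that the periodic points of that discriminant have Poissonian pair correlation in any given window of finite invariant measure. This is a microscopic form of Duke's theorem. When the points are ordered by length instead, we find the limiting pair correlation and gap distribution, and show that the local statistics are not Poissonian.
\end{abstract}

\maketitle

\section{Introduction}

The regular, even and backward continued fractions give rise to three Gauss shifts on $[1,\infty)\setminus\Q$:
\[
T_G(x)=\frac1{\{x\}},\qquad T_E(x)=\frac1{\operatorname{dist}(x,2\Z)},\qquad T_B(x)=\frac1{1-\{x\}} .
\]
Their periodic points are the QIs (quadratic irrationals) $\omega>1$ whose conjugate $\omega^*$ lies in $J_G=[-1,0]$, $J_E=[-1,1]$ and $J_B=[0,1]$, respectively. This is due to Galois for $T_G$; for $T_E$ and $T_B$ see \cite[Propositions 14 and 27]{BS}. In each case the shift preserves the measure $\mu_J$ with density
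\[
\mu_J'(x):=\int_J\frac{dy}{(x-y)^2},
\]
and this measure is infinite for $T_E$ and $T_B$.

The macroscopic distribution of these points is known in both natural orderings. When they are ordered by the length of the associated closed geodesic, Pollicott \cite{Po} proved equidistribution for $T_G$, and Ustinov \cite{Us} obtained a power saving. Boca and Siskaki \cite{BS} proved the corresponding effective theorems for $T_E$ and $T_B$. Duke's theorem (\cite{Du}, see also \cite{ELMV}) shows that the points of a single large discriminant are already equidistributed.

This paper asks whether periodic points also look random at the scale of their mean spacing. For a single discriminant $\Delta$, Linnik's basic lemma bounds the number of close pairs from above, with a loss of $\Delta^\eps$ (\cite{ELMV}). For the analogous lattice points on the sphere $x^2+y^2+z^2=n$, Bourgain, Rudnick and Sarnak \cite{BRS} conjectured Poissonian pair statistics. They announced an upper bound of the right order under GRH, and an asymptotic formula for almost all $n$ at distances close to $n^{-1/2}$, the mean spacing being about $n^{-1/4}$. Humphries and Radziwi{\l}{\l} \cite{HR} computed variances in thin annuli, and proved small scale equidistribution of closed geodesics in almost every ball. In other regimes, non-Poissonian limits are known for angles between reciprocal geodesics (\cite{BPPZ}) and for the roots of a fixed quadratic congruence (\cite{MW}).

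The statistics in \cite{BRS,HR} are averages over the whole space, and depend only on the relative position of two points or geodesics. The spacings of periodic points on an interval are not of this kind. They also depend on the place where two closed geodesics begin to travel together. So we have to count the close pairs, and we also have to locate them.

We now fix notation. Let $I,J$ be disjoint closed arcs of positive length in $\mathbb P^1(\R)$, and let $\RRR(I,J)$ be the set of QIs $\omega\in I$ with $\omega^*\in J$. If $\alpha$ is the initial point of $I$, we unfold by $t(\omega):=\mu_J([\alpha,\omega])/\mu_J(I)$. The \emph{marked pair correlation} of a set $\AAA\subset\RRR(I,J)$ with $n$ elements is the measure
\[
\nu_{\AAA}:=\frac1n\sum_{\substack{\omega_1,\omega_2\in\AAA\\ \omega_1\ne\omega_2}}
\delta_{(\omega_1,\ \omega_1^*,\ \omega_2^*,\ n(t(\omega_2)-t(\omega_1)))}
\]
on $I\times J\times J\times\R$. If the points $(\omega,\omega^*)$ were independent, with law proportional to $(x-y)^{-2}dx\,dy$, then $\nu_\AAA$ would converge to
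\[
d\nu_{\rm Poi}:=\frac{dx\,dy\,dz\,ds}{\mu_J(I)\,\mu_J'(x)\,(x-y)^2(x-z)^2}.
\]
By a \emph{box} we mean a product of subarcs of $I$, $J$, $J$ and a bounded interval.

Let $\RRR_\Delta(I,J)$ consist of the elements of $\RRR(I,J)$ of discriminant $\Delta$, and let $\DD(X)$ be the set of fundamental discriminants in $[X,2X]$. We say that $a_\Delta\to a$ \emph{for almost all $\Delta$} if, for every $\eps>0$, only $o(X)$ elements of $\DD(X)$ satisfy $|a_\Delta-a|>\eps$. Equivalently, the convergence holds along a set of fundamental discriminants of relative density one. Our main result is unconditional.

\begin{theorem}\label{thm1}
For all $I,J$ as above and every box $\BB$,
\[
\nu_{\RRR_\Delta(I,J)}(\BB)\longrightarrow\nu_{\rm Poi}(\BB)\qquad\text{for almost all }\Delta .
\]
\end{theorem}

Taking $I=[\alpha,\infty]$ and forgetting the conjugates, we obtain

\begin{cor}\label{cor2}
Let $T$ be one of $T_G,T_E,T_B$, with invariant measure $\mu$, and let $\alpha>1$ (or $\alpha\ge1$ for $T_G$). Let $\omega_1,\dots,\omega_n$ be the periodic points of $T$ in $[\alpha,\infty)$ of discriminant $\Delta$, and put $t_i=\mu([\alpha,\omega_i])/\mu([\alpha,\infty))$. For every $s>0$,
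\[
\frac1n\,\#\Big\{(i,j)\ \Big|\ i\ne j,\ |t_i-t_j|\le\frac sn\Big\}\longrightarrow 2s\qquad\text{for almost all }\Delta .
\]
\end{cor}

The ordering by length behaves differently. Let $\Lambda$ be a subgroup of finite index in $\PSL(2,\Z)$. Every real QI $\omega$ is the attracting fixed point of a unique primitive hyperbolic element $\gamma_\omega\in\Lambda$, whose translation length we denote by $\varrho(\omega)$. The lengths used in \cite{Po,Us,BS} come from $\Lambda=\PSL(2,\Z)$ for $T_G$ and $T_B$, and from the Theta group for $T_E$. Put $c_\Lambda:=(2\zeta(2)[\PSL(2,\Z):\Lambda])^{-1}$. Let $\mathbb P$ be the probability measure on $I\times J\times(0,1]$ proportional to $(x-y)^{-2}dx\,dy\,dv$. For $\sigma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Lambda$, set
\[
A_\sigma:=\frac{ax+b-y(cx+d)}{x-y},\qquad
s_\sigma:=c_\Lambda\,\mu_J'(x)\,\frac{(x-y)(\sigma x-x)}{v\,(\sigma x-y)},
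\]
and let $\Lambda(x,y,v):=\{\sigma\in\Lambda\mid\sigma\ne1,\ \sigma^{-1}y\in J,\ vA_\sigma^2\le1\}$.

\begin{theorem}\label{thm3}
Let $\AAA_R=\{\omega\in\RRR(I,J)\mid\varrho(\omega)\le R\}$, with unfolded points $t_1<\dots<t_n$. For every box $\BB$ and every $s>0$, as $R\to\infty$,
\begin{align*}
\nu_{\AAA_R}(\BB)&\longrightarrow\int\sum_{\sigma\in\Lambda(x,y,v)}\one_\BB(x,y,\sigma^{-1}y,s_\sigma)\,d\mathbb P<\infty,\\
\frac1n\,\#\Big\{i\ \Big|\ t_{i+1}-t_i\le\frac sn\Big\}&\longrightarrow
\mathbb P\big(0<s_\sigma\le s\text{ for some }\sigma\in\Lambda(x,y,v)\big).
\end{align*}
The first limit is singular with respect to $\nu_{\rm Poi}$, and the second is not the function $1-e^{-s}$.
\end{theorem}

The proof of Theorem \ref{thm1} has two parts. The number of classes of close pairs is a shifted convolution sum of length $\sqrt\Delta$ and conductor $\Delta$. In Sections \ref{s3} and \ref{s4} we evaluate it for almost all $\Delta$, by combining Heath-Brown's quadratic large sieve with the additive large sieve. In Section \ref{s5} we locate the pairs. Their equidistribution on average over $\Delta$ is a lattice point problem. To pass to individual discriminants, we use Atkin--Lehner involutions at the primes dividing the discriminant of the \emph{difference} of two forms; these move a pair without changing $\Delta$. Amplification through the Tur\'an--Kubilius inequality is familiar from multiplicative number theory (see \cite{Ka,Ta}). Theorem \ref{thm3} is simpler, and is proved by indexing neighbors by group elements, as in \cite{BPPZ}.

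\begin{remark}
We obtain no rate of convergence in Theorem \ref{thm1}. We expect that it holds for all fundamental discriminants and that the gaps of $\RRR_\Delta(I,J)$ are exponentially distributed, but neither statement is proved here.
\end{remark}

\section{Pairs of quadratic irrationals}\label{s2}

In this section we attach an integer and a frame to every pair of QIs of the same discriminant, and we count the classes of such pairs.

\subsection{Forms and frames}
Write $Q=[a,b,c]$ for $ax^2+bxy+cy^2$, and put $\langle Q,Q'\rangle=bb'-2ac'-2a'c$, so that $\disc Q=\langle Q,Q\rangle$. The group $G=\PGL(2,\R)$ acts by $gQ=\det(g)\,Q\circ g^{-1}$. This action preserves $\langle\ ,\ \rangle$, and it is conjugation on the matrices $\widehat Q=\left(\begin{smallmatrix}-b&-2c\\2a&b\end{smallmatrix}\right)$. Put $\Gamma=\PGL(2,\Z)$. If $\disc Q=\Delta>0$, the roots $\omega,\omega^*=(-b\pm\sqrt\Delta)/2a$ are the eigenlines of $\widehat Q$ for $\pm\sqrt\Delta$, so they depend $G$-equivariantly on $Q$. For fundamental $\Delta$, the map $Q\mapsto\omega$ is a bijection from integral forms to QIs of discriminant $\Delta$.

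By a \emph{pair} we mean two forms $Q_1,Q_2$ of the same discriminant $\Delta>0$. Put
\[
U:=Q_2-Q_1,\qquad V:=Q_1+Q_2,\qquad k:=\tfrac14\disc U=\tfrac12(\Delta-\langle Q_1,Q_2\rangle).
\]
Then $\langle U,V\rangle=0$ and $\disc V=4(\Delta-k)$, and $k\in\Z$ for integral pairs. The resultant of $Q_1$ and $Q_2$ is $k(k-\Delta)$, and
\begin{equation}\label{cross}
\frac k\Delta=\frac{(\omega_1-\omega_2)(\omega_1^*-\omega_2^*)}{(\omega_1-\omega_1^*)(\omega_2-\omega_2^*)}.
\end{equation}

Let $\TT$ be the space of triples of distinct points of $\mathbb P^1(\R)$. The group $G$ acts simply transitively on $\TT$ and preserves
\[
d\xi=\frac{dx\,dy\,dz}{|x-y|\,|y-z|\,|x-z|}.
\]
Projecting $z$ to the geodesic from $y$ to $x$ identifies $\Gamma\backslash\TT$ with the unit tangent bundle of the modular surface, and $d\xi$ with $(x-y)^{-2}dx\,dy$ times arc length. Thus $\Gamma\backslash\TT$ has volume $2\zeta(2)$.

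The \emph{frame} of a pair with $k\ne0,\Delta$ is $\xi=(\omega_1,\omega_1^*,\omega_2^*)\in\TT$. The pair is determined by $(\Delta,k,\xi)$. At the frame $\xi_0=(\infty,0,1)$ it is given by
\begin{equation}\label{normal}
Q_1=-\sqrt\Delta\,xy,\qquad U=\sqrt\Delta\,y^2-\frac k{\sqrt\Delta}(x-y)^2 .
\end{equation}

\subsection{The number of classes of pairs}
Let $\Delta$ be fundamental. Write $\chi_\Delta$ for the Kronecker symbol, $L_\Delta=L(1,\chi_\Delta)$ and $r(n)=\sum_{f\mid n,\,f>0}\chi_\Delta(f)$. For $p\mid\Delta$ put
\[
\kappa_p:=\begin{cases}1&\text{if }p\nmid k,\\ 1+(\Delta,k(k-\Delta))_p&\text{if }p\mid k,\end{cases}
\qquad\qquad \kappa:=\prod_{p\mid\Delta}\kappa_p,
\]
where $(\ ,\ )_p$ is the Hilbert symbol. The character $(\Delta,\cdot)_p$ has conductor $p^{v_p(\Delta)}$, so
\begin{equation}\label{hilb}
(\Delta,k(k-\Delta))_p=(\Delta,1-\Delta/k)_p=1\qquad\text{if }p\mid\Delta,\ p\nmid k .
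\end{equation}
Let $h(\Delta,k)$ be the number of $\Gamma$-orbits of integral pairs with invariants $\Delta$ and $k$. Formulas for such class numbers are classical (see \cite{HW,ELMV,Ri}). We prove the version needed here.

\begin{lemma}\label{class}
For $0<|k|<\Delta$ we have $h(\Delta,k)=\kappa\,r(k)\,r(\Delta-k)\ll_\eps\Delta^\eps$. Moreover, $\int_{\Z_p}\kappa_p\,dk=1-p^{-2}$ for $p\mid\Delta$.
\end{lemma}

\begin{proof}
Let $H$ be the rational quaternion algebra generated by $q_1,q_2$, with $q_i^2=\Delta$ and $q_1q_2+q_2q_1=2(\Delta-2k)$. Its local invariants are $(\Delta,k(k-\Delta))_p$, and it splits over $\R$. The elements $\alpha_i=(\Delta+q_i)/2$ and $\alpha_1\alpha_2$ have integral traces and norms, so $\alpha_1,\alpha_2$ generate an order. Through $q_i\mapsto\widehat Q_i$, integral pairs correspond to the isomorphisms $H\to M_2(\Q)$ that send both $\alpha_i$ into $M_2(\Z)$.

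All maximal orders of $M_2(\Q)$ are conjugate to $M_2(\Z)$, whose normalizer is $\Q^\times\operatorname{GL}(2,\Z)$. By the Skolem--Noether theorem, $h(\Delta,k)$ is therefore the number of maximal orders containing both $\alpha_i$ if $H$ splits, and it is $0$ otherwise. Hence $h(\Delta,k)=\prod_ph_p$. Here $h_p=0$ if $H_p$ is a division algebra. Otherwise $h_p\ge1$ is the number of vertices of the Bruhat--Tits tree that are stable under both $\alpha_i$. Put $u=v_p(k(\Delta-k))$. A prime $p\nmid\Delta$ divides at most one of $k$ and $\Delta-k$.

If $\chi_\Delta(p)=-1$, then $H_p$ splits exactly when $u$ is even, and then $\alpha_1$ stabilizes only one vertex. So $h_p=r(p^u)$.

If $\chi_\Delta(p)=1$, then $H_p$ splits. Choose coordinates with $Q_1=[0,\sqrt\Delta,0]$. Then $Q_2=[a,b,c]$ has $b\in\Z_p$ and $ac=k(k-\Delta)/\Delta$. The vertices stable under $\alpha_1$ form a line, along which $(a,c)$ becomes $(p^ja,p^{-j}c)$. So $h_p=u+1=r(p^u)$.

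If $p\mid\Delta$ and $H_p$ splits, take a vertex stable under both $\alpha_i$. Each $\alpha_i$ stabilizes exactly one other vertex, namely the neighbor given by the double root of $Q_i$ modulo $p$. The two neighbors agree exactly when $p$ divides the resultant, that is, when $p\mid k$. Together with \eqref{hilb}, this gives $h_p=\kappa_p$ for every $p\mid\Delta$.

Finally, $\kappa_p=\one_{p\mid k}+(\Delta,1-\Delta/k)_p$. The integral of $(\Delta,1-z)_p$ over $p^i\Z_p$ is $p^{-i}$ for $i\ge v_p(\Delta)$, and $0$ for all other $i\in\Z$. So the mean of $(\Delta,1-\Delta/k)_p$ over $v_p(k)=j$ is $1$ for $j=0$, is $-1/(p-1)$ for $j=1$, and vanishes for $j\ge2$. The integral of $\kappa_p$ is thus $p^{-1}+(1-p^{-1})-p^{-2}$.
\end{proof}

\section{Some estimates involving real characters}\label{s3}

Write $\ee(x)=e^{2\pi ix}$ and $\|a\|^2=X^{-1}\sum_{\Delta\in\DD(X)}|a(\Delta)|^2$. Let $\mathcal I$ be an interval, $\beta\in\R$ and $(a,q)=1$, and let $\psi$ be a primitive character modulo $q$. Completion gives the standard bounds
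\begin{equation}\label{complete}
\sum_{l\in\mathcal I}\ee\Big(\frac{al^2}q+\beta l\Big),\quad \sum_{l\in\mathcal I}\psi(l)\ee(\beta l)\ \ll\ \frac{|\mathcal I|}{\sqrt q}+\sqrt q\log 2q .
\end{equation}
We also use the additive large sieve (\cite[Chapter 7]{IK}) and Heath-Brown's inequality (\cite{HB})
\begin{equation}\label{HB}
\sum_{|d|\le X}\Big|\sum_{|n|\le N}a_n\chi_d(n)\Big|^2\ll_\eps(XN)^\eps(X+N)\sum_{|n|\le N}|a_n|^2,
\end{equation}
where $d$ runs over fundamental discriminants and $n$ over squarefree integers.

\begin{lemma}\label{short}
If $|c_m|\le1$, $\alpha_m\in\R$ and $1\le M\le X$, then
\[
\Big\|\sum_{m\le M}c_m\chi_\Delta(m)\ee(\alpha_m\Delta)\Big\|\ll X^\eps M^{1/2}(1+MX^{-1/2}).
\]
Moreover, $\|L_\Delta-\sum_{m\le Z}\chi_\Delta(m)/m\|\ll X^\eps Z^{-1/2}$ for $1\le Z\le X^{1/4}$.
\end{lemma}

\begin{proof}
Extend the sum to all integers $\Delta\in[X,2X]$ and open the square. If $n_0$ is the squarefree part of $mm'$, the character $\Delta\mapsto(\frac\Delta{mm'})$ has conductor between $n_0$ and $4n_0$. By \eqref{complete} and M\"obius inversion, the sum over $\Delta$ is $\ll X^\eps(Xn_0^{-1/2}+M)$. Since $\sum_{m,m'\le M}n_0^{-1/2}\ll M^{1+\eps}$, the first bound follows. For the second, apply the first to dyadic blocks in $Z<m\le X^{3/4}$, and use the P\'olya--Vinogradov inequality for $m>X^{3/4}$.
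\end{proof}

From now on $\eta>0$ is a small absolute constant. We write $A\lessapprox B$ if $A\ll X^{C\eta}B$ with $C$ absolute and independent of $\eta$, and $A\approx B$ if $A\lessapprox B\lessapprox A$.

\begin{lemma}\label{key}
Let $b,q\ge1$ and $c$ be integers with $b\mid q$ and $q\lessapprox1$. Suppose
\[
1\le M\ll X^{1/2},\qquad E\ge1,\qquad F\ge X^{1/8},\qquad EF\lessapprox X^{1/2},\qquad Y\approx MX/F .
\]
Let $\mathcal S$ be a set of pairs $(m,e)$ with $M\le m\le2M$, $|e|\le2E$ and $(m,qe)=1$. Put $\theta_{m,e}=c/q+b\,\overline{qe}/m$, where the bar denotes the inverse modulo $m$. If $\Psi(t),\Psi'(t)\ll_A(1+|t|)^{-A}$ for all $A$, then
\[
\sum_{|d|\le2X}\bigg|\frac1Y\sum_{\substack{(m,e)\in\mathcal S\\(m,d)=1}}\ \sum_{n\ne0}\chi_d(n)\Psi\Big(\frac nY\Big)\ee(n\theta_{m,e})\bigg|^2\lessapprox X^{1-1/24}.
\]
\end{lemma}

\begin{proof}
Write $n=n_0l_0^2$ with $n_0$ squarefree. Detect $(m,d)=1$ and $(l_0,d)=1$ by M\"obius sums over $u\mid(m,d)$ and $v\mid(l_0,d)$. Write $l_0=vl$, and split $l$ into dyadic ranges $[L,2L)$. The terms with $|n_0|>X^\eta Y/(vL)^2$ are negligible, and we omit them. Put
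\[
a_u(n)=\sum_{(m,e)\in\mathcal S,\ u\mid m}\ee(n\theta_{m,e}),\qquad
B_{u,v}(n_0)=\sum_{L\le l<2L}\Psi\Big(\frac{n_0v^2l^2}Y\Big)a_u(n_0v^2l^2).
\]
Each $d$ involves only $O(X^\eps)$ triples $(u,v,L)$. We apply Cauchy--Schwarz to these, drop the conditions $u,v\mid d$, and use \eqref{HB}. It then suffices to bound, for each $L$,
\[
\Sigma_L:=\frac1{Y^2}\Big(X+\frac Y{L^2}\Big)\sum_{u,v,n_0}|B_{u,v}(n_0)|^2 .
\]

Suppose first that $L\le MX^{-1/24}$. Cauchy--Schwarz in $l$ and the divisor bound show that the triple sum is $\lessapprox L\sum_u\sum_{|n|\le4X^\eta Y}|a_u(n)|^2$. The distinct points $\theta_{m,e}$ are $(2M)^{-2}$-spaced modulo $1$, and each occurs $O(1+E/M)$ times. Since $M^2\lessapprox Y$, the additive large sieve bounds the triple sum by $\lessapprox LYE(M+E)$. Hence
\[
\Sigma_L\lessapprox\Big(\frac{FL}M+1\Big)E(M+E)\lessapprox X^{1-1/24}.
\]

Suppose next that $L>MX^{-1/24}$. The denominator of $n_0v^2\theta_{m,e}$ lies between $m/(n_0v^2,m)$ and $qm$. Summing over $l$ first, by \eqref{complete} and partial summation, we get
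\[
\sum_u|B_{u,v}(n_0)|\lessapprox E\sum_{m\le2M}\Big(\frac{L\,(n_0v^2,m)^{1/2}}{\sqrt M}+\sqrt M\Big)\lessapprox X^{1/24}EL\sqrt M .
\]
There are $\lessapprox Y/L^2$ pairs $(v,n_0)$, and $Y/L^2\lessapprox X$. Hence
\[
\Sigma_L\lessapprox\frac XY\,X^{1/12}E^2M\approx X^{1/12}E^2F\lessapprox X^{1+1/12-1/8}.\qedhere
\]
\end{proof}

\section{Estimating the number of classes of close pairs}\label{s4}

By \eqref{cross}, the pairs relevant to Theorem \ref{thm1} have $k$ of size about $\sqrt\Delta$. In this section we count their classes.

\begin{proposition}\label{mass}
Let $w\in C_c^\infty(\R\setminus\{0\})$. For $X^{1/2-\eta}\le K\le X^{1/2}$,
\[
\sum_{\Delta\in\DD(X)}\bigg|\sum_kh(\Delta,k)\,w\Big(\frac kK\Big)-\frac{2L_\Delta^2}{\zeta(2)}\,K\int w\bigg|\ll_wKX^{1-\eta/3}.
\]
\end{proposition}

\begin{proof}
Write $\chi=\chi_\Delta$. Let $a_0$ and $b_0$ be the largest divisors of $k$ and $\Delta-k$ composed of primes dividing $\Delta$. Suppose $\kappa\,r(k)\ne0$. Then $\chi(k/a_0)=1$, so Hilbert reciprocity and \eqref{hilb} give $\chi((\Delta-k)/b_0)=1$. Pairing complementary divisors in Lemma \ref{class}, we obtain in all cases
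\begin{equation}\label{hyper}
h(\Delta,k)=2\kappa\sum_{f\mid k}\ \sum_{\substack{m\mid\Delta-k\\ m^2\le(\Delta-k)/b_0}}\chi(fm),
\end{equation}
where a term with equality has weight $\frac12$.

\smallskip
\emph{Step 1: the common factors of $k$ and $\Delta$.}
Consider triples $(a,b,u)$ of positive integers, where $a$ and $b$ have the same prime factors and $u$ is squarefree and prime to $a$. Put
\[
\varpi(\Delta,k):=\mu(u)\,\one_{u\mid(k,\Delta)}\prod_{p\mid a}\kappa_p\,\one\big[p\mid\Delta,\ v_p(k)=v_p(a),\ v_p(\Delta-k)=v_p(b)\big],
\]
with $\mu$ the M\"obius function. The sum of $\varpi$ over $u$ is $\kappa$ if $(a,b)=(a_0,b_0)$, and $0$ otherwise. So in \eqref{hyper} we may replace $\kappa,b_0$ by $\varpi,b$ and sum over all triples. We have $\varpi\ll X^\eps$, and $\varpi$ depends only on $\Delta$ and $k$ modulo $q:=(abu)^3$. When $\varpi\ne0$, every prime factor of $q$ divides $\Delta$.

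The number $s=abu^2$ is squarefull. As $au\mid k$ and $bu\mid\Delta-k$, a triple is relevant for only $O(KX/s)$ pairs $(\Delta,k)$. Thus the triples with $s>X^\eta$ contribute $O(KX^{1-\eta/2+\eps})$ in total, and $O(X^\eta)$ triples remain. Let $\overline\varpi(\Delta)$ be the mean of $\varpi$ over $k$ modulo $q$. It is $O(X^\eps s^{-1/2})$, and it vanishes unless $s\mid\Delta^\infty$. Lemma \ref{class} and the bound $\sum_{s\mid\Delta^\infty}s^{-\eps}\ll X^\eps$ give
\begin{equation}\label{local}
\sum_{abu^2\le X^\eta}\overline\varpi(\Delta)=\prod_{p\mid\Delta}(1-p^{-2})+O(X^{-\eta/2+\eps}).
\end{equation}

Fix a remaining triple, and put $\vartheta=X^{-2\eta}$. Errors of total size $O(\vartheta KX^{1+\eps})$ are acceptable. Cut the range of $\Delta$ into intervals $[X',(1+\vartheta)X')$. On each of them, replace the bound on $m$ by $m\le Z:=\sqrt{X'/b}$. This affects $O(K\cdot\vartheta Z\cdot\vartheta X/Z)$ triples $(k,m,\Delta)$ per interval, which is acceptable. We are left with
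\[
S(\Delta):=\sum_k\varpi(\Delta,k)\,w\Big(\frac kK\Big)\sum_{f\mid k}\ \sum_{m\mid\Delta-k,\ m\le Z}\chi(fm).
\]
We claim that on each interval, up to acceptable errors,
\begin{equation}\label{claim}
\Big\|S-\overline\varpi\,\frac{L_\Delta^2}{L(2,\chi^2)}\,K\int w\Big\|\lessapprox X^{1/2-1/48}.
\end{equation}
Since $L(2,\chi^2)=\zeta(2)\prod_{p\mid\Delta}(1-p^{-2})$, the proposition follows from \eqref{local} and \eqref{claim} when $\eta$ is small enough.

Take a smooth partition $1=\sum_F\phi(f/F)$ for $f\ge1$, where $F=1,2,4,\dots$ and $\phi$ is supported in $[\frac12,2]$. Let $\phi_0(f)$ be the part with $F\le X^{1/8}$. Write $S=S_1+S_2+S_3$, where $S_1$ and $S_2$ carry the weight $\phi_0(f)$ and have $m\le X^{1/4}$ and $m>X^{1/4}$ respectively. In every nonzero term, $q$, $f$ and $m$ are pairwise coprime.

\smallskip
\emph{Step 2: the sum $S_1$.}
Here the sum over $k$ equals $\overline\varpi K(fm)^{-1}\int w+O(qX^\eps)$. The errors add up to $\lessapprox X^{3/8}$. The main terms add up to $\overline\varpi K\int w$ times
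\[
\sum_j\frac{\mu(j)\chi(j)^2}{j^2}\bigg(\sum_f\frac{\chi(f)}f\,\phi_0(jf)\bigg)\bigg(\sum_{m\le X^{1/4}/j}\frac{\chi(m)}m\bigg).
\]
Both brackets are $O(\log X)$, so we may truncate at $j\le X^{1/16}$. By Lemma \ref{short} and partial summation, each bracket then differs from $L_\Delta$ by $O(X^{-1/32+\eps})$ in norm. So $S_1$ supplies the main term in \eqref{claim}.

\smallskip
\emph{Step 3: the sum $S_2$.}
Fix $f$ and the residues of $\Delta$ and $k$ modulo $q$. By Poisson summation, the sum of $w(k/K)$ over the admissible $k$ is
\[
\frac K{qfm}\sum_{j\in\Z}\widehat w\Big(\frac{jK}{qfm}\Big)\,c_{j,m}\,\ee\Big(\frac{j\,\overline{qf}}m\,\Delta\Big),
\]
where $|c_{j,m}|=1$ and $c_{j,m}$ is independent of $\Delta$. Apply Lemma \ref{short} for each $j$ and each dyadic range $m\asymp M$. As $X^{1/4}\ll M\ll X^{1/2}$, we find
\[
\|S_2\|\lessapprox\max_M\sum_{f\le2X^{1/8}}\Big(\frac K{fM}+1\Big)M^{1/2}\lessapprox X^{3/8}.
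\]

\smallskip
\emph{Step 4: the sum $S_3$.}
Fix $F>X^{1/8}$ and write $k=ef$. We may impose $(e,m)=1$, because $(e,m)$ divides $\Delta$. Restrict to $m\in[M,(1+\vartheta)M)$ and $\pm e\in[E,(1+\vartheta)E)$, where $EF\asymp K$. Put
\[
W(t):=w(\pm EFt/K)\,\phi(t),\qquad F_*:=\frac{Fm\Delta}{MX'} .
\]
Replacing $w(ef/K)\phi(f/F)$ by $W(f/F_*)$ changes each weight by $O(\vartheta)$. By the divisor bound, this is acceptable.

Factor $\Delta=d'd$ into coprime fundamental discriminants, where $d'$ is made of the primes dividing $q$ (possibly $d'=1$). Then $|d'|$ divides $q$. Fix $d'$ and the residues of $d,m,e,f$ modulo $q$, say $f\equiv f_0$. There are $\lessapprox1$ choices in all, and $\varpi\,\chi_{d'}(fm)$ is now constant. For $(m,d)=1$, Poisson summation modulo $qm|d|$ gives
\[
\chi_d(m)\sum_{\substack{f\equiv f_0\ (q)\\ ef\equiv\Delta\ (m)}}\chi_d(f)\,W\Big(\frac f{F_*}\Big)
=\frac{\chi_d(q)\,\tau(\chi_d)}Y\sum_{n\ne0}\chi_d(n)\,\widehat W\Big(\frac nY\Big)\ee(n\theta_{m,e}),
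\]
where $\tau(\chi_d)$ is the Gauss sum and
\[
Y=\frac{qm|d|}{F_*}=\frac{qMX'}{|d'|F},\qquad
\theta_{m,e}=\frac{f_0\,\overline{m|d|}}q+\frac{|d'|\,\overline{qe}}m .
\]
The factor $|d|$ has cancelled from the second fraction, since $\Delta\,\overline{|d|}\equiv|d'|\pmod m$. The first fraction is fixed by the chosen residues, and $Y$ is independent of $m$ and $d$. As $|\tau(\chi_d)|^2\le2X$, Lemma \ref{key} gives $\|S_3\|^2\lessapprox X^{1-1/24}$, up to the acceptable errors. This proves \eqref{claim}.
\end{proof}

\section{Distribution of the frames of close pairs}\label{s5}

The purpose of this section is to prove the following statement, in which the inner sum runs over the integral pairs of discriminant $\Delta$.

\begin{proposition}\label{frames}
For $f\in C_c(\TT)$ and $w\in C_c^\infty(\R\setminus\{0\})$,
\[
\sum_{\Delta\in\DD(X)}\bigg|\sum_{(Q_1,Q_2)}f(\xi)\,w\Big(\frac k{\sqrt X}\Big)-\frac{L_\Delta^2\sqrt X}{\zeta(2)^2}\int f\,d\xi\int w\bigg|=o(X^{3/2}).
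\]
\end{proposition}

We may assume that $f$ is real and $w\ge0$. Fix a nonnegative $\psi\in C_c^\infty(0,\infty)$ equal to $1$ on $[1,2]$, and give each pair the weight $\Omega:=\psi(\Delta/X)\,w(k/\sqrt X)$. Let $\PP_\ell$ be the set of integral pairs, of \emph{arbitrary} positive discriminant, such that $k$ is not a square and
\[
U=\ell U_0,\qquad U_0=[\lambda,\beta,\gamma]\ \text{ primitive}.
\]
Note that $\lambda\ne0$ on $\PP_\ell$.

\subsection{Averaging over the discriminant}

\begin{lemma}\label{ucount}
Let $\lambda\ne0$ and $q\ge1$ be integers, and let $\mathcal I,\mathcal H$ be intervals with $|\mathcal I|\ll|\lambda|$. The number of $(\beta,\gamma)$ in a given class modulo $q$ with $\beta\in\mathcal I$ and $\beta^2-4\lambda\gamma\in\mathcal H$ is
\[
\frac{|\mathcal I||\mathcal H|}{4|\lambda|q^2}+O_{q,\eps}\Big(|\lambda|^{1/2+\eps}+\frac{|\mathcal H|}{|\lambda|}\Big).
\]
\end{lemma}

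\begin{proof}
For each $\beta$, the number of $\gamma$ is $|\mathcal H|/(4|\lambda|q)$ plus a function of $\beta^2/(4\lambda q)$ modulo $1$. This function is the indicator of an arc minus its length. By \eqref{complete}, $\sum_\beta\ee(j\beta^2/4\lambda q)\ll_q(j,\lambda)^{1/2}|\lambda|^{1/2+\eps}$. Now apply the Erd\H os--Tur\'an inequality with $j\le|\lambda|$.
\end{proof}

For $\xi=g\xi_0$ with $|\det g|=1$, let $\sys(\xi)$ be the length of a shortest nonzero vector of $g^{-1}\Z^2$. This function is $\Gamma$-invariant and at most $2$. The sets $\{\sys\ge\tau\}$ are compact in $\Gamma\backslash\TT$.

\begin{lemma}\label{cusp}
For $\ell\le X^{1/10}$ and $0<\tau\le2$, the number of $\Gamma$-orbits in $\PP_\ell$ with $\Omega\ne0$ and $\sys(\xi)\le\tau$ is $O(\tau^2\ell^{-2}X^{3/2})$.
\end{lemma}

\begin{proof}
Choose a representative for which $(x,y)^T=g^{-1}(1,0)^T$ is a shortest vector and $0\le\beta<2|\lambda|$. Write $V=2Q_1+U=[A,B,C]$. Evaluating \eqref{normal} at $(x,y)$ gives $\pm\ell\lambda=\sqrt\Delta\,y^2+O(\tau^2)$. Since $\lambda\ne0$, it follows that
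\[
\sqrt X\,y^2\ll\ell|\lambda|\ll\tau^2\sqrt X,\qquad A\ll A_0:=\tau X^{1/4}|\ell\lambda|^{1/2}.
\]
The relation $\langle U,V\rangle=0$ reads $\beta B-2\gamma A=2\lambda C$. It gives
\[
\disc V=(B-A\beta/\lambda)^2-4kA^2/(\ell\lambda)^2,
\]
and hence $B\ll\sqrt X$.

The congruence $\beta B\equiv2\gamma A\pmod\lambda$ has at most $2|\lambda|$ solutions modulo $\lambda$, and $|\lambda|\ll A_0\ll\sqrt X$. So each $U_0$ admits $O(A_0\sqrt X/|\lambda|)$ forms $V$. By Lemma \ref{ucount}, each $\lambda$ admits $O(\sqrt X/\ell^2)$ pairs $(\beta,\gamma)$. Summing over $|\lambda|\ll\tau^2\sqrt X/\ell$ completes the proof.
\end{proof}

If $p\nmid2\ell$ and $p\,\|\,k$, then $U$ has a double root $\theta_p\in\mathbb P^1(\mathbb F_p)$ modulo $p$. Among the primitive forms over $\Z_p$, the proportion whose discriminant is exactly divisible by $p$ is
\[
\pi_p:=\frac{p^2-1}{p^3-1}\Big(1-\frac1p\Big)\sim\frac1p,
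\]
and all $p+1$ double roots are equally frequent. For a $\Gamma$-invariant function $\Phi$ of the pair, put
\[
\EE_X\Phi:=X^{-3/2}\sum_{\Gamma\backslash\PP_\ell}\Omega\,\Phi .
\]

\begin{lemma}\label{first}
Fix $\ell$. There is $c=c(\ell,\psi,w)\ge0$ with the following property. Let $S$ be a finite set of primes not dividing $2\ell$. Let $\Phi$ be a bounded continuous $\Gamma$-invariant function on $\TT\times\prod_{p\in S}\mathbb P^1(\mathbb F_p)$, and let $\overline\Phi(\xi)$ be its mean over the finite factors. Then
\[
\lim_{X\to\infty}\EE_X\Big[\Phi\big(\xi,(\theta_p)\big)\prod_{p\in S}\one_{p\|k}\Big]=c\prod_{p\in S}\pi_p\int_{\Gamma\backslash\TT}\overline\Phi\,d\xi .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{cusp}, we may assume that $\Phi$ has compact support modulo $\Gamma$. After unfolding and a partition of unity, it suffices to evaluate $\sum\Omega f(\xi)$ over the pairs in $\PP_\ell$ with $p\,\|\,k$ and prescribed $\theta_p$ for all $p\in S$. Here $f$ is smooth and supported in a compact set of triples of finite points.

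On this support $\omega_2=\omega_1+O(X^{-1/2})$, by \eqref{cross}. The leading coefficient of $Q_i$ is $\sqrt\Delta/(\omega_i-\omega_i^*)$. Therefore $U,V\ll\sqrt X$, $|\lambda|\asymp\sqrt X$ and $\gamma=\beta^2/4\lambda+O(1)$. In particular, only $O(X)$ forms $U_0$ occur. Also, $f(\xi)\psi(\Delta/X)$ is a fixed smooth function of $(U,V)/\sqrt X$.

Fix $U_0$. Then $V$ runs over the integral solutions of $\langle U_0,V\rangle=0$ with $V\equiv U\pmod2$. There are none if $\ell\beta$ is odd. Otherwise they form a coset of the plane lattice $2(U_0^\perp\cap\Z^3)$, which has covolume $\asymp\sqrt X$. If its shortest vector has length $m(U_0)$, it has a fundamental domain of diameter $O(\sqrt X/m(U_0))$. So the sum over $V$ equals
\[
c_0(\beta)\,\mathcal F(U_0)+O\Big(\frac{\sqrt X}{m(U_0)}\Big),\qquad
\mathcal F(U_0):=\int\Omega f(\xi)\,\delta(\langle U_0,V\rangle)\,dV,
\]
where $c_0(\beta)$ depends only on $\ell$ and the parity of $\beta$. If a fixed form $V_0\ne0$ is orthogonal to $U_0$, then $V_0(-\beta/2\lambda,1)\ll X^{-1/2}$, and this holds for only $o(X)$ forms $U_0$. Hence the errors add up to $o(X^{3/2})$.

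By scaling, $\mathcal F/\sqrt X$ differs by $o(1)$ from a fixed continuous, compactly supported function of $(\lambda,\beta,\disc U_0)/\sqrt X$. By Lemma \ref{ucount}, the sum of $\mathcal F$ over a fixed class modulo $q$ is therefore $q^{-3}\int\mathcal F\,dU_0+o(X^{3/2})$. The forms $U_0$ of square discriminant number $O(X^{3/4+\eps})$, by the divisor bound. Those divisible by a prime larger than $P$ number $O(X/P)$. So we may sieve for primitivity, and the required sum is
\[
c_1\prod_{p\in S}\frac{\pi_p}{p+1}\int\mathcal F\,dU_0+o(X^{3/2}),
\]
with $c_1$ depending only on $\ell$. The measure $\Omega\,\delta(\langle U_0,V\rangle)\,dU_0\,dV$ is $G$-invariant. Hence $\int\mathcal F\,dU_0=c_X\int f\,d\xi$, with $c_X$ independent of $f$. The scaling above shows that $c_XX^{-3/2}$ converges.
\end{proof}

\subsection{Passing to individual discriminants}
For $\theta\in\mathbb P^1(\mathbb F_p)$, choose an integral matrix $h_\theta$ such that $h_\theta\Z^2$ is the sublattice of index $p$ that reduces to $\theta$. The normalized Hecke operator on $L^2(\Gamma\backslash\TT)$ is $\mathsf T_p\varphi(\xi)=\frac1{p+1}\sum_\theta\varphi(h_\theta^{-1}\xi)$. We use the known fact (\cite{COU}) that
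\begin{equation}\label{hecke}
\|\mathsf T_p\varphi\|_2\longrightarrow0\quad\text{as }p\to\infty,\qquad\text{if }\int\varphi\,d\xi=0 .
\end{equation}

\begin{lemma}\label{invol}
Let $p\nmid2\ell$. The map $(Q_1,Q_2)\mapsto(h_{\theta_p}^{-1}Q_1,h_{\theta_p}^{-1}Q_2)$ is an involution of the set of $\Gamma$-orbits in $\PP_\ell$ with $p\,\|\,k$. It preserves $\Delta$ and $k$.
\end{lemma}

\begin{proof}
The map is well defined on orbits, because the sublattice depends equivariantly on the pair. We may therefore assume $\theta_p=(1:0)$, so that $U=[pa,pb,c]$ with $p\nmid ac$. The relation $\langle U,V\rangle=0$ shows that $p$ divides the leading coefficient of $V$, and hence those of $Q_1$ and $Q_2$. With $h_{\theta_p}=\operatorname{diag}(1,p)$, the map is $[A,B,C]\mapsto[A/p,B,pC]$. So the new pair is integral. Its difference $[a,pb,pc]$ has content $\ell$ and double root $(0:1)$. A second application uses $\operatorname{diag}(p,1)$ and restores the original pair.
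\end{proof}

\begin{proof}[Proof of Proposition \ref{frames}]
The function
\[
\varphi(\xi):=\sum_{g\in\Gamma}f(g\xi)-\frac1{2\zeta(2)}\int f\,d\xi
\]
is bounded and continuous on $\Gamma\backslash\TT$, and has mean zero. By Proposition \ref{mass}, it suffices to show that the sum of $\epsilon(\Delta)\,\Omega\,\varphi(\xi)$ over all $\Gamma$-orbits of integral pairs is $o(X^{3/2})$. Here $\epsilon$ is an arbitrary function, depending on $X$, that is supported on $\DD(X)$ and bounded by $1$.

If $k$ is a square, or if $U$ has content larger than $X^{1/10}$, then $k$ lies in a set of $O(X^{2/5})$ integers. By Lemma \ref{class}, such orbits contribute $O(X^{7/5+\eps})$. By Lemma \ref{cusp}, the sets $\PP_\ell$ with $\ell_0<\ell\le X^{1/10}$ contribute $O(X^{3/2}/\ell_0)$. It remains to prove that $\EE_X[\epsilon\varphi]\to0$ for fixed $\ell$.

Let $S$ be a finite set of primes not dividing $2\ell$, and put
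\[
\mathcal L=\sum_{p\in S}\pi_p,\qquad Z=\sum_{p\in S}\one_{p\|k},\qquad
Z'=\sum_{p\in S}\one_{p\|k}\,\varphi(h_{\theta_p}^{-1}\xi).
\]
The involutions of Lemma \ref{invol} preserve both $\epsilon(\Delta)$ and $\Omega$. Thus $\EE_X[\epsilon\varphi Z]=\EE_X[\epsilon Z']$, and so
\[
\mathcal L\,\big|\EE_X[\epsilon\varphi]\big|\le\|\varphi\|_\infty\,\EE_X|Z-\mathcal L|+\EE_X|Z'| .
\]
The right side no longer involves $\epsilon$. Expanding the squares and applying Lemma \ref{first} to sets of at most two primes, we get
\[
\lim\EE_X(Z-\mathcal L)^2\ll\mathcal L,\qquad
\lim\EE_X Z'^2\ll\mathcal L+\sum_{p\ne p'}\pi_p\pi_{p'}\|\mathsf T_p\varphi\|_2\|\mathsf T_{p'}\varphi\|_2 ,
\]
with constants independent of $S$. By Cauchy--Schwarz,
\[
\limsup_{X\to\infty}\big|\EE_X[\epsilon\varphi]\big|\ll\mathcal L^{-1/2}+\max_{p\in S}\|\mathsf T_p\varphi\|_2 .
\]
Since $\sum_p\pi_p$ diverges, \eqref{hecke} lets us make the right side arbitrarily small.
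\end{proof}

\section{Pair correlation of quadratic irrationals of given discriminant}\label{s6}

This section completes the proof of Theorem \ref{thm1}. The statement is invariant under $\PSL(2,\Z)$, so we may assume that $I$ and $J$ are compact intervals in $\R$. The closed geodesics of discriminant $\Delta$ have total length $2\sqrt\Delta\,L_\Delta$. By Duke's theorem, in the form proved in \cite{ELMV}, they equidistribute in $\Gamma\backslash\TT$. Hence
\begin{equation}\label{duke}
n:=|\RRR_\Delta(I,J)|\sim\frac{\sqrt\Delta\,L_\Delta}{\zeta(2)}\,\mu_J(I).
\end{equation}

We first discard the pairs with unusually small $k$. Given $C\ge1$, let $N_\tau(\Delta)$ be the number of pairs of distinct $\omega_1,\omega_2\in\RRR_\Delta(I,J)$ with $|\omega_1-\omega_2|\le C/\sqrt X$ and $|k|\le\tau\sqrt X$.

\begin{lemma}\label{tail}
For $0<\tau\le1$, we have $\sum_{\Delta\in\DD(X)}N_\tau(\Delta)\ll_C(\tau^{1/2}+o(1))X^{3/2}$.
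\end{lemma}

\begin{proof}
By \eqref{cross}, $k\ne0$ and $|\omega_1-\omega_2|\gg|k|/X$. So $|\omega_1-\omega_2|$ lies in one of $O(1+\log(\sqrt X/|k|))$ dyadic ranges. The maps $z\mapsto(z-\omega_1)/(z-\omega_1^*)$ lie in a fixed compact subset of $G$. If $g\in\Gamma$ takes one pair to another in the same range, then in these coordinates $g$ is multiplication by a number of size $\asymp1$. Thus $g$ lies in a fixed finite set, and
\[
N_\tau(\Delta)\ll\sum_{0<|k|\le\tau\sqrt X}h(\Delta,k)\Big(1+\log\frac{\sqrt X}{|k|}\Big).
\]
Use Lemma \ref{class} for $|k|\le X^{1/2-\eta}$. For the remaining dyadic ranges of $k$, use Proposition \ref{mass} and the standard bound $\sum_{\Delta\in\DD(X)}L_\Delta^2\ll X$.
\end{proof}

Suppose that Theorem \ref{thm1} fails for a box $\BB$. Then there is $\eps_0>0$ such that, for a sequence of $X\to\infty$, at least $\eps_0X$ elements of $\DD(X)$ satisfy
\begin{equation}\label{bad}
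|\nu_{\RRR_\Delta(I,J)}(\BB)-\nu_{\rm Poi}(\BB)|>\eps_0 .
\end{equation}
The values $L_\Delta$ have a limiting distribution on $(0,\infty)$ (see \cite{GS}). So for half of these discriminants, $L_\Delta$ lies in a fixed compact subset of $(0,\infty)$. For them, \eqref{duke} shows that the pairs counted by $\BB$ have $|\omega_1-\omega_2|\le C/\sqrt X$, with $C$ fixed.

By Lemma \ref{tail}, the inequality $N_{16^{-j}}(\Delta)\le2^{-j}\sqrt X$ fails only for a proportion $O(2^{-j})+o(1)$ of the discriminants. Use this for all large $j$, and use Proposition \ref{frames} for a countable dense family of test functions. A diagonal argument then provides a subsequence of $X$, and for each $X$ a discriminant satisfying \eqref{bad}, such that:
\begin{itemize}
\item[(a)] $L_\Delta$ and $\Delta/X$ converge to positive limits;
\item[(b)] the measures $\zeta(2)^2L_\Delta^{-2}X^{-1/2}\sum\delta_{(\xi,\,k/\sqrt X)}$, summed over the pairs of discriminant $\Delta$, converge vaguely on $\TT\times(\R\setminus\{0\})$ to the product of $d\xi$ and Lebesgue measure;
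\item[(c)] $\lim_{\tau\to0}\limsup_XN_\tau(\Delta)/\sqrt X=0$.
\end{itemize}

By (c), we may restrict to $|k|\ge\tau\sqrt X$ and let $\tau\to0$ at the end. By \eqref{cross}, the points $(\xi,k/\sqrt X)$ counted by $\BB$ then lie in a compact set, so (b) applies. Write $\xi=(x,y,z)$. The condition $\omega_2\in I$ matters only when $x$ is within $o(1)$ of an endpoint of $I$. By \eqref{cross} and \eqref{duke},
\[
s:=n\big(t(\omega_2)-t(\omega_1)\big)=(1+o(1))\,\frac{L_\Delta\,\mu_J'(x)}{\zeta(2)}\cdot\frac{(x-y)(x-z)}{z-y}\cdot\frac k{\sqrt\Delta}.
\]
By (a), the region defined by $\BB$ converges, and its limit has a boundary of measure zero. Changing variables from $k$ to $s$, we find
\[
\frac1n\cdot\frac{L_\Delta^2}{\zeta(2)^2}\,d\xi\,dk\ \sim\ \frac{dx\,dy\,dz\,ds}{\mu_J(I)\,\mu_J'(x)\,(x-y)^2(x-z)^2}=d\nu_{\rm Poi}.
\]
So $\nu_{\RRR_\Delta(I,J)}(\BB)\to\nu_{\rm Poi}(\BB)$ along our sequence. This contradicts \eqref{bad} and proves Theorem \ref{thm1}. Corollary \ref{cor2} follows, because $\nu_{\rm Poi}(I\times J\times J\times[-s,s])=2s$.

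\section{Spacings of quadratic irrationals ordered by length}\label{s7}

In this section we prove Theorem \ref{thm3}. After conjugating by an element of $\Lambda$, we may again assume that $I$ and $J$ are compact intervals in $\R$. The equidistribution of closed geodesics (\cite[Chapter 5]{Ro}; see \cite{Us,BS} for the three shifts) gives, for all such intervals,
\begin{equation}\label{macro}
|\AAA_R|\sim c_\Lambda\,\mu_J(I)\,e^R .
\end{equation}
Consequently, the points $(x,y,v)=(\omega,\omega^*,e^{\varrho(\omega)-R})$, for $\omega\in\AAA_R$, equidistribute with respect to $\mathbb P$.

Write $\gamma_\omega=h\operatorname{diag}(\lambda,\lambda^{-1})h^{-1}$, with $h=\left(\begin{smallmatrix}x&y\\1&1\end{smallmatrix}\right)$ and $\lambda=e^{\varrho(\omega)/2}$. For a second point $\omega'$, the matrix $h^{-1}h'$ is bounded and its lower left entry is $O(|\omega-\omega'|)$. Hence
\begin{equation}\label{norm}
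\|\gamma_\omega^{-1}\gamma_{\omega'}\|\ll\frac\lambda{\lambda'}+\frac{\lambda'}\lambda+\lambda\lambda'\,|\omega-\omega'| .
\end{equation}
Fix $C$. By \eqref{norm}, an interval of length $2Ce^{-R}$ contains $O_C(1)$ points with $R-j-1<\varrho\le R-j$, for each $j\ge0$. So there are $O((j+1)e^{R-j})$ pairs at distance at most $Ce^{-R}$ whose smaller length lies in this range. For both limits in the theorem we may therefore ignore the pairs with $j>j_0$, and let $j_0\to\infty$ at the end. The same bound shows that the first limit is finite. For the remaining pairs, \eqref{norm} puts $\sigma=\gamma_\omega^{-1}\gamma_{\omega'}$ in a fixed finite set.

Fix $\sigma\ne1$. The first column of $h^{-1}\sigma h$ is $(A_\sigma,C_\sigma)^T$, where $C_\sigma/A_\sigma=(x-\sigma x)/(\sigma x-y)$. Let $(x,y,v)$ range over a compact set on which $vA_\sigma\ne0$. As $R\to\infty$, the matrix $\operatorname{diag}(\lambda,\lambda^{-1})h^{-1}\sigma h$ has trace $\sim\lambda A_\sigma$ and expanding eigenvector $(1,(C_\sigma/A_\sigma+o(1))\lambda^{-2})^T$. Its contracting direction tends to that of $h^{-1}\sigma^{-1}h\,(0,1)^T$. So $\gamma_\omega\sigma$ is hyperbolic, and its length $\varrho'$ and fixed points $x',y'$ satisfy, uniformly,
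\[
e^{\varrho'-R}=vA_\sigma^2+o(1),\qquad y'=\sigma^{-1}y+o(1),\qquad
e^R(x'-x)=\frac{(x-y)(\sigma x-x)}{v\,(\sigma x-y)}+o(1).
\]
By \eqref{macro}, the last relation says that $n(t(x')-t(x))=s_\sigma+o(1)$. Also by \eqref{macro}, only $O(Re^{R/2})$ of the relevant elements $\gamma_\omega\sigma$ are not primitive. The boundaries of all the conditions in the theorem are $\mathbb P$-null, since $s_\sigma$ is almost everywhere a nonzero multiple of $1/v$. Equidistribution now gives both limits. The first is carried by the countably many hypersurfaces $z=\sigma^{-1}y$, so it is singular.

It remains to exclude the exponential law. Let $p/q\in I$. The components of $(p,q)^T$ in the basis $(x,1)^T,(y,1)^T$ are $O(q)$ and $O(q|\omega-p/q|)$. Since $\gamma_\omega^{-1}(p,q)^T$ is a nonzero integral vector,
\[
1\ll q/\lambda+q\lambda\,|\omega-p/q| .
\]
Fix a large $u$ and put $Q=e^{R/2}/u$. Around each of the $\gg Q^2$ reduced fractions in $I$ with $Q\le q\le2Q$, take the interval of radius $cue^{-R}$, where $c$ is a small constant. These intervals are disjoint. By the last inequality, they contain only points of $\AAA_R$ with $\lambda\ll Q$, and there are $O(Q^2)$ such points in all. So at least half of the intervals contain $O(1)$ points. It follows that the gaps with $n(t_{i+1}-t_i)>c'u$ have total length $\gg Q^2ue^{-R}=1/u$, where $c'>0$ and the implied constant are independent of $u$. Under the exponential law, this total would be at most $(1+c'u)e^{-c'u}+o(1)$. This is impossible for large $u$, and Theorem \ref{thm3} is proved.

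\end{document}
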